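\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Deferred Acceptance and Noncommutative Rank]{A Deferred Acceptance Algorithm for the Noncommutative Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the noncommutative rank of an $n\times n$ linear matrix in $m$ variables can be read off from the least solution of a two-point boundary value problem for subspaces. This gives a deterministic combinatorial algorithm, over an arbitrary field, that finds the noncommutative rank, the smallest optimal shrunk subspace and a certificate of optimality in $O(mn^4)$ field operations. It uses no blow-up, field extension or numerical approximation, and over the rationals its intermediate numbers have polynomial length without any rounding. For generic partitioned matrices with blocks of any fixed size, the number of operations is cubic.
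\end{abstract}

\maketitle

\section*{Introduction}

Let $A_1,\dots,A_m$ be $n\times n$ matrices over a field. The noncommutative Edmonds problem asks for the rank $r$ of $A_1x_1+\cdots+A_mx_m$ over the free skew field. By a theorem of M.~Fortin and C.~Reutenauer \cite{FR}, $n-r$ is the maximum of $\dim X-\dim\sum_iA_iX$ over all subspaces $X$, and a maximizer is called an optimal shrunk subspace. The problem thus generalizes bipartite matching. It is solvable in deterministic polynomial time, but the known methods are far heavier than those for matchings. Operator scaling \cite{GGOW} works in characteristic zero, and its analysis calls for on the order of $n^2$ rounds or more, each multiplying all $m$ matrices. To obtain a shrunk subspace from it one needs a modified iteration and a rounding procedure \cite{FSG}; see \cite{DSW} for a recent analytic method. The algorithm of G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam \cite{IQS} works over every field, but passes through field extensions and blow-ups $\sum_iA_i\otimes Z_i$, whose order can exceed $n^2$. M.~Hamada and H.~Hirai \cite{HH} avoid both by convex optimization on a CAT(0) space. They point out that their algorithm is very slow, and that over $\mathbf{Q}$ the bit size of its subspaces may grow exponentially. This leaves the problem of finding a combinatorial algorithm that needs no blow-up, no field extension and no separate control of the bit size. H.~Hirai and Y.~Iwamasa \cite{HI} solved it for generic partitioned matrices with $2\times2$ blocks.

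Here we solve it for all linear matrices. Our algorithm is a sequence of Gaussian elimination steps, each involving one of the given matrices. Over any field it computes $r$, the smallest optimal shrunk subspace, and a certificate of optimality consisting of two flags, in $O(m(r+1)n^3)$ field operations (Theorem \ref{thm:main}). To our knowledge this is the best deterministic bound for general input, even for the value $r$ alone. Over $\mathbf{Q}$ the unmodified algorithm runs in polynomial bit time (Theorem \ref{thm:bits}). For a $\mu\times\nu$ array of $2\times2$ blocks it finds the rank in $O(\mu\nu\min\{\mu,\nu\})$ operations, against $O((\mu\nu)^2\min\{\mu,\nu\})$ in \cite{HI}, and the same bound holds for the noncommutative rank with blocks of any fixed size. We do not construct a matrix of maximum rank in the span of the $A_i$, and we claim nothing about the general commutative Edmonds problem. Randomized algorithms based on the blow-up bounds of \cite{DM,Iwamasa} can be faster than ours, for instance when $m$ is large.

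For bipartite graphs the algorithm is the deferred acceptance procedure of D.~Gale and L.~S.~Shapley \cite{GS}, run with several levels as in T.~Kavitha's work \cite{Kavitha}. Stable matchings were treated as fixed points by A.~Subramanian \cite{Subramanian} and by T.~Fleiner \cite{Fleiner}, who also extended them to matroids. Our point is that this scheme still works on lattices of subspaces, with maps of arbitrary rank in place of edges. Another expression of the noncommutative rank as a matching number appears in \cite[Theorem 4]{Gap}.

In \S1 we fix the notation and collect what we need about echelon forms and heights. The boundary value problem is introduced in \S2, where we show that it determines $r$ and the smallest optimal shrunk subspace, and compare it with stable matchings. The algorithm, its bit complexity and the partitioned case are treated in \S3. An appendix improves the operation count when the $A_i$ have low rank.

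\section{Noncommutative rank}

\subsection{Matrix Setup} Let $F$ be a field, $U=F^{n_1}$, $V=F^{n_2}$ and $n:=\max\{n_1,n_2\}$. Let $A_1,\dots,A_m:U\to V$ be linear maps. A {\it cover} is a pair $(P,Q)$ of subspaces $P\subseteq U$, $Q\subseteq V$ with $A_iP\subseteq Q$ for all $i$. Writing $|\cdot|$ for the dimension, we put
\begin{equation}\label{eq:r}
r:=\min\big\{\,|U/P|+|Q| : (P,Q)\ \text{is a cover}\,\big\}.
\end{equation}
The number $|U/P|+|Q|$ is the {\it size} of the cover, and a cover of size $r$ is {\it optimal}. In an optimal cover, $P$ is an optimal shrunk subspace and $Q=\sum_iA_iP$. By \cite[Theorem 1]{FR}, $r$ equals the rank of $\sum_iA_ix_i$ over the free skew field. We work only with \eqref{eq:r}. A {\it field operation} is an arithmetic operation or a zero test in $F$.

\subsection{Module Setup} The definitions of covers and of $r$ make sense when $U$ and $V$ are modules of finite length over any ring, the $A_i$ are homomorphisms, and $|\cdot|$ denotes the length. Lemma \ref{lem:weak} and Propositions \ref{prop:least}, \ref{prop:value} and \ref{prop:smallest} hold in this generality, with the proofs given below.

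\subsection{Echelon Forms and Heights} The {\it leading position} of a nonzero vector of $F^N$ is the index of its first nonzero coordinate. The leading positions of the nonzero vectors of a subspace $S$ are its {\it pivots}, and there are $|S|$ of them. Suppose that the reduced row echelon basis of $S$ is known, and let $w\notin S$. To obtain the reduced row echelon basis of $S+Fw$, clear the coordinates of $w$ at the pivots of $S$, normalize the result, and use it to clear its leading position in the old rows. This takes $O(N^2)$ field operations. We call the normalized vector the {\it new row}. Its leading position is not a pivot of $S$.

For a subspace $S\subseteq\mathbf{Q}^N$, let $h(S)$ be the logarithm of the Euclidean covolume of the lattice $S\cap\mathbf{Z}^N$ in its real span, with $h(0):=0$. This is the logarithmic height of W.~M.~Schmidt \cite{Schmidt}. By the Cauchy--Binet formula, $e^{2h(S)}$ is the sum of the squares of the maximal minors of a basis of the lattice. Hence $h(S)\geq0$. By Cramer's rule, the entries of the reduced row echelon basis of $S$ can be written over one common denominator, with this denominator and all numerators bounded in absolute value by $e^{h(S)}$. Coordinate subspaces have height $0$, and $h$ is additive on external direct sums.

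\section{Observation}

\subsection{Ladders} A {\it word} is a finite sequence $(T_1,\dots,T_L)$ whose terms belong to $\{A_1,\dots,A_m\}$. Throughout, $T^{-1}Y$ denotes a preimage.

\begin{definition}
A {\it ladder} for the word $(T_1,\dots,T_L)$ is a family of subspaces $X_t\subseteq U$, $Y_t\subseteq V$, $0\leq t\leq L$, such that $X_0=U$, $Y_L=0$ and
\begin{equation}\label{eq:ladder}
X_t=X_{t-1}\cap T_t^{-1}Y_t,\qquad Y_{t-1}=Y_t+T_tX_{t-1}\qquad(1\leq t\leq L).
\end{equation}
\end{definition}

The two boundary conditions are imposed at opposite ends. Both chains decrease, and \eqref{eq:ladder} says that $T_t$ induces an isomorphism $X_{t-1}/X_t\to Y_{t-1}/Y_t$. Therefore
\begin{equation}\label{eq:value}
s:=|U/X_t|+|Y_t|
\end{equation}
does not depend on $t$. We call $s=|U/X_L|=|Y_0|$ the {\it value} of the ladder.

\begin{lemma}\label{lem:weak}
The value of a ladder is at most the size of any cover $(P,Q)$. If the two are equal, then $X_L\subseteq P$ and
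\begin{equation}\label{eq:tight}
Q\cap Y_{t-1}=(Q\cap Y_t)+T_t(P\cap X_{t-1})\qquad(1\leq t\leq L).
\end{equation}
\end{lemma}
\begin{proof}
Since $T_tP\subseteq Q$, the isomorphism induced by $T_t$ restricts to an injection
\begin{equation*}
(P\cap X_{t-1})/(P\cap X_t)\longrightarrow(Q\cap Y_{t-1})/(Q\cap Y_t).
\end{equation*}
Thus $f(t):=|P\cap X_t|-|Q\cap Y_t|$ is nondecreasing, and
\begin{equation*}
|P|-|Q|\leq f(0)\leq f(L)=|P\cap X_L|\leq|X_L|=|U|-s.
\end{equation*}
This is the first assertion. In the case of equality, $P\cap X_L=X_L$ and $f$ is constant. All the injections above are then onto, which is \eqref{eq:tight}.
\end{proof}

\begin{proposition}\label{prop:least}
Every word has a ladder $(X_t,Y_t)$ that is contained, term by term, in every family of subspaces $(X'_t,Y'_t)$ satisfying $X'_0=U$ and
\begin{equation}\label{eq:super}
X'_t\supseteq X'_{t-1}\cap T_t^{-1}Y'_t,\qquad Y'_{t-1}\supseteq Y'_t+T_tX'_{t-1}\qquad(1\leq t\leq L).
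\end{equation}
In particular, it is the least ladder for the word.
\end{proposition}
\begin{proof}
Fix $X_0=U$ and $Y_L=0$. The right-hand sides of \eqref{eq:ladder} define an order-preserving map on the tuples $(X_1,\dots,X_L,Y_0,\dots,Y_{L-1})$. Its iterates, starting from the zero tuple, increase. They become constant since $|U|$ and $|V|$ are finite, and the limit is a ladder. By induction, each iterate is contained in every family satisfying \eqref{eq:super}.
\end{proof}

\subsection{Periodic Words} For $c\geq1$, let $W_c$ be the word of length $L=mc$ obtained by writing $(A_1,\dots,A_m)$ down $c$ times.

\begin{proposition}\label{prop:value}
Let $(X_t,Y_t)$ be a ladder for $W_c$ of value $s$. Then, for some $1\leq k\leq c$, the pair $(X_{km},Y_{(k-1)m})$ is a cover of size at most $s+\lfloor s/c\rfloor$. Hence
\begin{equation}\label{eq:sandwich}
s\leq r\leq s+\lfloor s/c\rfloor.
\end{equation}
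If $c>r$, then $s=r$ and $X_{(k-1)m}=X_{km}$ for some $k$.
\end{proposition}
\begin{proof}
Fix $k$. Each $A_i$ equals $T_t$ for some $t$ with $(k-1)m<t\leq km$, and so
\begin{equation*}
A_iX_{km}\subseteq T_tX_t\subseteq Y_t\subseteq Y_{(k-1)m}.
\end{equation*}
Thus $(X_{km},Y_{(k-1)m})$ is a cover. By \eqref{eq:value} its size is $s+z_k$, where $z_k:=|X_{(k-1)m}/X_{km}|$. As $z_1+\cdots+z_c=s$, some $z_k$ is at most $\lfloor s/c\rfloor$. Together with Lemma \ref{lem:weak} this gives \eqref{eq:sandwich}. If $c>r$, then $c>s$ and $\lfloor s/c\rfloor=0$.
\end{proof}

For the least ladder, the cover found in this way is canonical.

\begin{proposition}\label{prop:smallest}
Let $(X_t,Y_t)$ be the least ladder for $W_c$, and suppose that $X_{(k-1)m}=X_{km}$ for some $1\leq k\leq c$. Then $(X_{km},Y_{km})$ is an optimal cover, and it is contained in every optimal cover.
\end{proposition}
\begin{proof}
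Put $a:=(k-1)m$. By \eqref{eq:value} we also have $Y_a=Y_{a+m}$. The preceding proof shows that $(X_a,Y_a)$ is a cover of size $s$. By Lemma \ref{lem:weak} it is optimal and $s=r$.

Let $(P,Q)$ be any optimal cover, so that $X_L\subseteq P$ and \eqref{eq:tight} holds. The idea is to move the part of the ladder that lies outside $(P,Q)$ one period to the left. Set $X_t:=X_L$ and $Y_t:=0$ for $t>L$, and define
\begin{equation*}
X'_t:=(P\cap X_t)+X_{t+m},\qquad Y'_t:=(Q\cap Y_t)+Y_{t+m}\qquad(a\leq t\leq L).
\end{equation*}
Then $(X'_a,Y'_a)=(X_a,Y_a)$, and we put $(X'_t,Y'_t):=(X_t,Y_t)$ for $t<a$ as well. We claim that \eqref{eq:super} holds. This is clear for $t\leq a$. Let $a<t\leq L$ and write $T:=T_t$.

Suppose first that $t+m>L$. Since $X_L\subseteq P$, we have $(X'_j,Y'_j)=(P\cap X_j,Q\cap Y_j)$ for $j=t-1,t$. Then \eqref{eq:super} follows from \eqref{eq:ladder} and $TP\subseteq Q$.

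Suppose next that $t+m\leq L$, so that $T_{t+m}=T$. Then $Y'_t\subseteq Y'_{t-1}$ and
\begin{equation*}
TX'_{t-1}\subseteq(Q\cap Y_{t-1})+Y_{t+m-1}=Y'_{t-1},
\end{equation*}
which gives the second inclusion in \eqref{eq:super}. For the first, let $x\in X'_{t-1}$ satisfy $Tx\in Y'_t$. Write $x=p+u$ and $Tx=q+v$ with $p\in P$, $u\in X_{t+m-1}$, $q\in Q$ and $v\in Y_{t+m}$. Then
\begin{equation*}
Tu-v=q-Tp\in Q\cap Y_{t+m-1}.
\end{equation*}
By \eqref{eq:tight} at $t+m$, there is $p'\in P\cap X_{t+m-1}$ with $T(u-p')\in Y_{t+m}$. Hence $u-p'\in X_{t+m}\subseteq X_t$. Also $x\in X_{t-1}\cap T^{-1}Y_t=X_t$, and so $p+p'=x-(u-p')$ lies in $P\cap X_t$. Thus $x=(p+p')+(u-p')\in X'_t$, and the claim is proved.

By Proposition \ref{prop:least}, we get $X_t\subseteq P+X_{t+m}$ and $Y_t\subseteq Q+Y_{t+m}$ for $a\leq t\leq L$. Applying this at $t=a,a+m,\dots,L-m$ yields $X_a\subseteq P+X_L=P$ and $Y_a\subseteq Q+Y_L=Q$.
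\end{proof}

\subsection{A Min-Max Formula} Over a field, a ladder can be condensed into a short certificate.

\begin{corollary}\label{cor:minmax}
The number $r$ is the largest $s$ for which there are a basis $u_1,\dots,u_{n_1}$ of $U$, linearly independent vectors $v_1,\dots,v_s\in V$ and indices $i(1),\dots,i(s)$ such that, for $1\leq k\leq s$,
\begin{equation}\label{eq:cert}
A_{i(k)}u_k=v_k,\qquad A_{i(k)}u_j\in\mathrm{span}\{v_{k+1},\dots,v_s\}\quad\text{for all }j>k.
\end{equation}
\end{corollary}
\begin{proof}
Given \eqref{eq:cert}, the spaces $X_k:=\mathrm{span}\{u_j:j>k\}$ and $Y_k:=\mathrm{span}\{v_j:j>k\}$ form a ladder of value $s$ for $(A_{i(1)},\dots,A_{i(s)})$. So $s\leq r$ by Lemma \ref{lem:weak}.

Conversely, Proposition \ref{prop:value} provides a ladder of value $r$. For $t=1,\dots,L$ in turn, list vectors of $X_{t-1}$ that form a basis modulo $X_t$. This gives $u_1,\dots,u_r$, to which we append a basis of $X_L$. If $u_k$ was listed at step $t$, take $A_{i(k)}:=T_t$ and $v_k:=T_tu_k$. The $v_k$ obtained at step $t$ form a basis of $Y_{t-1}$ modulo $Y_t$, and $T_tX_t\subseteq Y_t$. This gives both the independence and \eqref{eq:cert}.
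\end{proof}

\begin{example}
Let $U=V=F^3$ and $A_ix=e_i\times x$ for $i=1,2,3$. These maps span the alternating $3\times3$ matrices, all of which are singular. Nevertheless \eqref{eq:cert} holds with the indices $(1,3,2)$, with $(u_1,u_2,u_3)=(e_2,e_1,e_3)$ and with $(v_1,v_2,v_3)=(e_3,e_2,e_1)$. So $r=3$ is certified without any blow-up.
\end{example}

\subsection{Bipartite Graph Case: Relation to Earlier Work} Suppose that the $A_i$ are the matrix units given by the edges of a bipartite graph. Regard the terms of $W_c$ as the edges of a multigraph. Let the vertices on the side of $U$ prefer earlier terms, and those on the side of $V$ later ones. For a ladder of coordinate subspaces, \eqref{eq:ladder} says that the edge $t$ is used exactly when neither of its ends has an edge that it prefers. Such ladders are therefore the stable matchings in the sense of \cite{GS}. In this case Proposition \ref{prop:least} is an instance of the fixed-point argument in \cite{Fleiner}, and the ratio $c/(c+1)$ implied by \eqref{eq:sandwich} is the one obtained in \cite{Kavitha}.

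For general $A_i$, \cite[Theorem 4]{Gap} realizes $r$ by a matching of maximal entries of the tensor $(A_1,\dots,A_m)$ in suitable bases. Corollary \ref{cor:minmax} is a formula of the same kind. What the algorithm needs beyond such a formula is Proposition \ref{prop:value}: {\it every} ladder for one word, fixed in advance, is optimal. Alternating images and preimages also occur in the Wong sequences used in \cite{IQS}. Those are taken with respect to a current matrix of large rank in a blow-up, whereas \eqref{eq:ladder} never forms a linear combination of the $A_i$.

\section{Results}

\subsection{The Algorithm} We use the setup of \S\S1.1. For a linear map $T:U\to V$ and subspaces $X\subseteq U$, $Y\subseteq V$, put
\begin{equation}\label{eq:G}
G_T(X,Y):=\begin{bmatrix}1&T\\0&1\end{bmatrix}(Y\oplus X)=\{(y+Tx,x):x\in X,\ y\in Y\}\subseteq V\oplus U.
\end{equation}
The projection of this space to $V$ is $Y+TX$, and its intersection with $U$ is $X\cap T^{-1}Y$. Hence, as in Zassenhaus's method for sums and intersections, one echelon form with the coordinates of $V$ placed first displays both right-hand sides of \eqref{eq:ladder}.

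Given a word $(T_1,\dots,T_L)$, place {\it stations} $1,\dots,L$ on a line from left to right. Each station keeps a reduced row echelon basis of a subspace of $V\oplus U$, initially empty. Station $t$ processes an incoming vector as follows.
\begin{itemize}
\item[1$^\circ$] If $u\in U$ arrives from the left, it adds $(T_tu,u)$ to its subspace. If $v\in V$ arrives from the right, it adds $(v,0)$.
\item[2$^\circ$] Let $(v',u')$ be the new row. If $v'\neq0$, it sends $v'$ to the left. Otherwise it sends $u'$ to the right.
\end{itemize}
A vector sent to the left of station $1$ or to the right of station $L$ leaves the line. We feed the standard basis vectors of $U$ to station $1$ one at a time, waiting after each until a vector has left the line. This is the whole procedure.

At any moment, let $X_0$ be the span of the vectors fed so far, and let $Y_L:=0$. For $1\leq t\leq L$, let $X_t$ and $Y_{t-1}$ be the spans of the vectors that station $t$ has sent to the right and to the left, respectively.

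\begin{lemma}\label{lem:run}
The procedure is well defined and has the following properties.
\begin{itemize}
\item[(a)] The vectors sent by one station in one direction are linearly independent.
\item[(b)] Suppose that the vectors processed so far by station $t$ span $X\subseteq U$ and $Y\subseteq V$. Then the station holds $G_{T_t}(X,Y)$, and
\begin{equation*}
X_t=X\cap T_t^{-1}Y,\qquad Y_{t-1}=Y+T_tX.
\end{equation*}
\item[(c)] Each station processes at most $2n$ vectors, and the procedure ends with the least ladder for the word.
\end{itemize}
\end{lemma}
\begin{proof}
We prove (a) and (b) by induction on the number of processed vectors. By (a), or by the choice of the fed vectors, an incoming vector is independent of the earlier ones from the same side. The block matrix in \eqref{eq:G} is invertible. So 1$^\circ$ increases the dimension of the stored space $G$ by one, the new row exists, and $G$ keeps the form asserted in (b).

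Now $|G|$ is the sum of the dimensions of its projection to $V$ and of $G\cap U$. Hence exactly one of these two spaces grows, and it grows by one dimension. The pivots of both spaces are pivots of $G$, and the leading position of the new row is not an old pivot of $G$. Thus, if $v'\neq0$, then $v'$ is outside the old projection and extends it to the new one. If $v'=0$, then $u'$ extends the old intersection to the new one. This proves (a) and (b).

By (a), a station processes at most $n_1+n_2$ vectors, and so the procedure ends. At that point $X_0=U$ and no vector is waiting, so (b) gives \eqref{eq:ladder}. The expressions in (b) are increasing in $X$ and $Y$. By induction, the current spaces are therefore contained at every moment in those of the least ladder. Hence the final ladder is the least one.
\end{proof}

\begin{theorem}\label{thm:main}
Over any field, the following can be computed deterministically with $O(m(r+1)n^3)$ field operations{\rm:} the noncommutative rank $r$, the smallest optimal cover, and a certificate \eqref{eq:cert} with $s=r$.

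Moreover, for $0<\varepsilon\leq1$, a ladder of some value $s\leq r$ and a cover of size at most $(1+\varepsilon)s$ can be computed with $O(mn^3/\varepsilon)$ field operations.
\end{theorem}
\begin{proof}
Processing one vector takes $O(n^2)$ operations. By Lemma \ref{lem:run}, we obtain bases of all the spaces of the least ladder for $W_c$ with $O(mcn^3)$ operations. The second assertion follows from Proposition \ref{prop:value} with $c=\lceil1/\varepsilon\rceil$.

For the first, run the procedure for $W_1$. By \eqref{eq:sandwich} the resulting value $s_1$ satisfies $s_1\leq r\leq2s_1$. Run it again for $W_c$ with $c:=2s_1+1$, so that $r<c\leq2r+1$. By Proposition \ref{prop:value} the value is now $r$, and comparing dimensions finds a $k$ with $X_{(k-1)m}=X_{km}$. By Proposition \ref{prop:smallest}, $(X_{km},Y_{km})$ is the smallest optimal cover. Finally, $X_{t-1}\neq X_t$ for at most $r$ values of $t$, so the construction in the proof of Corollary \ref{cor:minmax} takes $O(rn^3)$ further operations.
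\end{proof}

\subsection{Bit Complexity} In general, polynomially many sums and intersections of rational subspaces can create numbers of exponential length. This does not happen here, for two reasons. The total height of the two outputs of a station exceeds that of its two inputs by at most an additive term. Moreover, the run can be viewed as a circuit in which each output is used at most once, like the networks of \cite{Subramanian}.

Let $F=\mathbf{Q}$. Multiplying an $A_i$ by a nonzero scalar changes neither covers nor ladders. So we may assume that all entries are integers of absolute value at most $M$, where $M\geq1$. Put $\kappa:=2n\log(1+nM)$. The next lemma is a variant of the well-known submodularity of the height.

\begin{lemma}\label{lem:height}
For $T\in\{A_1,\dots,A_m\}$ and subspaces $X\subseteq U$, $Y\subseteq V$,
\begin{equation*}
h(X\cap T^{-1}Y)+h(Y+TX)\leq h\big(G_T(X,Y)\big)\leq h(X)+h(Y)+\kappa.
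\end{equation*}
\end{lemma}
\begin{proof}
Let $\Lambda$ be the lattice of integer points of $G_T(X,Y)$. The block matrix in \eqref{eq:G} is unimodular, so it maps the integer points of $Y\oplus X$ onto $\Lambda$. Its operator norm is at most $1+nM$, and $\Lambda$ has rank at most $2n$. This gives the second inequality.

The sublattice $\Lambda_0:=\Lambda\cap U$ consists of the integer points of $X\cap T^{-1}Y$. The covolume of $\Lambda$ is the product of those of $\Lambda_0$ and $\Lambda_1$, where $\Lambda_1$ is the projection of $\Lambda$ to the orthogonal complement of $\Lambda_0$. The orthogonal projection onto $V$ does not increase volumes. It maps $\Lambda_1$ bijectively onto the projection of $\Lambda$, which is a sublattice of finite index in the integer points of $Y+TX$. Hence the covolume of $\Lambda_1$ is at least $e^{h(Y+TX)}$, which gives the first inequality.
\end{proof}

\begin{theorem}\label{thm:bits}
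Over $\mathbf{Q}$, every number occurring in the exact algorithm of Theorem \ref{thm:main} has $O(m^2n^4\log(1+nM))$ bits when written in lowest terms. In particular, the algorithm runs in polynomial time in the Turing model.
\end{theorem}
\begin{proof}
Consider a run for a word of length $L$. A {\it step} is the feeding or the processing of one vector, so there are $N\leq n+2nL$ steps. Let $X_t(\tau)$ and $Y_t(\tau)$ be the current spaces after step $\tau$.

A vector sent to a station is processed in the very next step. Thus, after step $\tau+1$, each station has processed exactly the vectors sent to it during the first $\tau$ steps. By Lemma \ref{lem:run} (b), station $t$ then holds $G_{T_t}(X_{t-1}(\tau),Y_t(\tau))$, and for {\it all} $1\leq t\leq L$ we have
\begin{align*}
X_t(\tau+1)&=X_{t-1}(\tau)\cap T_t^{-1}Y_t(\tau),\\
Y_{t-1}(\tau+1)&=Y_t(\tau)+T_tX_{t-1}(\tau).
\end{align*}
Put $E(\tau):=\sum_{t=1}^L\big(h(X_t(\tau))+h(Y_{t-1}(\tau))\big)$, so that $E(0)=0$. The spaces $X_0(\tau)$ and $Y_L(\tau)$ are coordinate subspaces, and heights are nonnegative. Summing Lemma \ref{lem:height} over the stations, we get
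\begin{equation*}
E(\tau+1)\leq\sum_{t=1}^Lh\big(G_{T_t}(X_{t-1}(\tau),Y_t(\tau))\big)\leq E(\tau)+L\kappa.
\end{equation*}
So every space ever held by a station has height at most $H:=NL\kappa$. In Theorem \ref{thm:main} we have $L\leq m(2n+1)$, whence $H=O(m^2n^4\log(1+nM))$.

By \S\S1.3, each stored basis has a common denominator and numerators of $O(H)$ bits. The same holds for each vector sent, since it is part of a stored row. One step forms $T_tu$, subtracts a combination of the stored rows whose coefficients are coordinates of the added vector, divides by one coordinate, and subtracts a multiple of the result from each old row. All numbers met on the way therefore have $O(H)$ bits. The vectors $u_k$ of the certificate can be selected among the vectors sent. Indeed, the vectors sent to the right by one station have distinct leading positions, and one takes those in the basis of $X_{t-1}$ whose leading positions are not pivots of $X_t$. So the bound covers the certificate too.
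\end{proof}

\subsection{Partitioned Matrices} Suppose that $U=\bigoplus_\alpha U_\alpha$ and $V=\bigoplus_\beta V_\beta$, with coordinate summands of dimension at most $d$. Suppose also that each $A_i$ consists of one block: it has range in some $V_\beta$ and vanishes on all summands of $U$ but one. The linear matrix is then a generic partitioned matrix. Its optimal covers give the largest zero blocks in the block triangularization problem of \cite{IIM}; see \cite{HH}.

\begin{theorem}\label{thm:blocks}
In this situation, $r$ and the smallest optimal cover can be computed with $O(m(r+1)d^3+nd)$ field operations. Over $\mathbf{Q}$ the algorithm runs in polynomial time in the Turing model.
\end{theorem}
\begin{proof}
Let the block of $T_t$ go from $U_\alpha$ to $V_\beta$. By induction on the steps, every vector sent lies in a single summand, and the space held by station $t$ is the direct sum of its intersections with $V_\beta\oplus U_\alpha$ and with each remaining summand. Its reduced row echelon basis splits accordingly. A vector in one of the remaining summands continues in the same direction. It is changed only by a nonzero factor and by a combination of the vectors of that summand that passed before it.

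Hence no span changes if we send each vector directly to the next station, in its direction of travel, whose block involves its summand. Station $t$ then keeps only a basis in $V_\beta\oplus U_\alpha$. It processes at most $2d$ vectors, at a cost of $O(d^2)$ each, and there are $O(m(r+1))$ stations.

The number $|X_{t-1}/X_t|$ is the number of vectors that station $t$ received from the left, minus the number that it sent to the right. These counts give the value of the ladder and the index $k$. The cover $(X_{km},Y_{km})$ is spanned by the vectors that crossed the position between stations $km$ and $km+1$. Writing these down, and feeding the basis of $U$, costs $O(nd)$. The stored bases are blocks of those in the original procedure, so the bound of Theorem \ref{thm:bits} remains valid.
\end{proof}

\begin{corollary}\label{cor:blocks}
For fixed $d$, the noncommutative rank of a $\mu\times\nu$ array $(A_{\alpha\beta}x_{\alpha\beta})$ with blocks of size at most $d\times d$ can be computed with $O(\mu\nu\min\{\mu,\nu\})$ field operations. For $2\times2$ blocks this also computes the rank in commuting variables.
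\end{corollary}
\begin{proof}
Here $m\leq\mu\nu$ and $r\leq d\min\{\mu,\nu\}$. For $2\times2$ blocks, the rank in commuting variables is given by \eqref{eq:r}, by the min-max theorem of S.~Iwata and K.~Murota \cite{IM}; see \cite[\S1]{HI}.
\end{proof}

\begin{remark}
The algorithm of \cite{HI} also returns a scalar substitution of maximum rank, which Corollary \ref{cor:blocks} does not. For larger blocks, a scalar substitution of rank $r$ need not exist.
\end{remark}

\appendix

\section{More on the Operation Count}

We show that the factor $mn$ in Theorem \ref{thm:main} can be replaced by the sum of the ranks of the $A_i$. This appendix concerns field operations only. We assume that no $A_i$ is zero.

\begin{proposition}
Put $\rho:=\sum_i\mathrm{rank}\,A_i$. Then $r$ and the smallest optimal cover can be computed deterministically with $O(\rho rn^2)$ field operations.
\end{proposition}
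\begin{proof}
Factor each $A_i$ through $F^{\mathrm{rank}\,A_i}$, at a total cost of $O(\rho n^2)$. It suffices to implement a station for $T=BC$, where $B$ has $\ell=\mathrm{rank}\,T$ columns, with $O(n\ell)$ operations per vector, so that Lemma \ref{lem:run} (a) and the two identities displayed in (b) still hold. The proof of (c) uses nothing else, and each $A_i$ occurs at $O(r)$ stations.

For a subspace $Y\subseteq V$, let $R_Y$ be the projection with kernel $Y$ onto the vectors that vanish at the pivots of $Y$. We arrange that every vector sent to the left has leading coefficient $1$ and vanishes at the pivots of the span of the vectors sent to the left earlier by the same station. If $y$ is such a vector for the span $Y$, and $p$ is its leading position, then
\begin{equation}\label{eq:R}
R_{Y+Fy}\,v=R_Yv-(R_Yv)_p\,y\qquad(v\in V).
\end{equation}

A station whose processed vectors span $X$ and $Y$ stores $C$, the matrix $R_YB$, and at most $\ell$ pairs $(v_j,x_j)$. Here $x_j\in X$ and $v_j=R_YTx_j$, and the $v_j$ form a basis of $R_YTX$ with distinct leading positions. The pivots of $Y+TX$ are these positions together with the pivots of $Y$. To {\it reduce} a pair means to subtract multiples of the stored pairs, in increasing order of leading position, so that its first component vanishes at the leading positions of all the $v_j$. This costs $O(n\ell)$.

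Suppose that $x\notin X$ arrives. Reduce $(R_YBCx,x)$ to $(v,x')$, so that $v=R_YTx'$. If $v=0$, then $x'\in(X+Fx)\cap T^{-1}Y$ and $x'\notin X$, and we send $x'$ to the right. Otherwise we store $(v,x')$ and send $v$, normalized, to the left.

Suppose that $y$ arrives, with leading position $p$. Reduce $(y,0)$ to $(v,x')$, so that $x'\in X$ and $v=y+R_YTx'$. If $v=0$, then $Tx'$ lies in $Y+Fy$ but not in $Y$, and we send $x'$ to the right. Otherwise we send $v$, normalized, to the left. If some stored $v_k$ has leading position $p$, it was used with a nonzero coefficient in the reduction. In that case we discard $(v_k,x_k)$, and store $(v,x')$ if $v\neq0$. Finally we apply \eqref{eq:R} to the columns of $R_YB$ and to the first components of the stored pairs. None of these first components now has leading position $p$, so their leading positions are unchanged, and they form a basis of $R_{Y+Fy}TX$ of the required kind.

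In both cases, a vector $v$ sent to the left is nonzero and vanishes at the pivots of the old $Y+TX$. So it lies outside that space and respects our convention. Thus each incoming vector produces one vector that enlarges $X\cap T^{-1}Y$ or $Y+TX$. The dimensions of these two spaces add up to $|X|+|Y|$, which has grown by exactly one. Hence the vectors sent remain bases of the two spaces, as required.
\end{proof}

In particular, $O(mn^3)$ field operations suffice when the ranks of the $A_i$ are bounded. We do not know whether this bound can be reached for arbitrary ranks.

\begin{thebibliography}{99}

\bibitem{DM} H.~Derksen and V.~Makam, Polynomial degree bounds for matrix semi-invariants, {\it Adv.~Math.} {\bf 310} (2017), 44--63.

\bibitem{DSW} M.~L.~Do\u{g}an, K.~Sakabe and M.~Walter, Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters, arXiv:2609.06633.

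\bibitem{Fleiner} T.~Fleiner, A fixed-point approach to stable matchings and some applications, {\it Math.~Oper.~Res.} {\bf 28} (2003), 103--126.

\bibitem{FR} M.~Fortin and C.~Reutenauer, Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank, {\it S\'em.~Lothar.~Combin.} {\bf 52} (2004), Art.~B52f.

\bibitem{FSG} C.~Franks, T.~Soma and M.~X.~Goemans, Shrunk subspaces via operator Sinkhorn iteration, Proc.~SODA 2023; arXiv:2207.08311.

\bibitem{GS} D.~Gale and L.~S.~Shapley, College admissions and the stability of marriage, {\it Amer.~Math.~Monthly} {\bf 69} (1962), 9--15.

\bibitem{GGOW} A.~Garg, L.~Gurvits, R.~Oliveira and A.~Wigderson, Operator scaling: theory and applications, {\it Found.~Comput.~Math.} {\bf 20} (2020), 223--290.

\bibitem{HH} M.~Hamada and H.~Hirai, Computing the nc-rank via discrete convex optimization on CAT(0) spaces, {\it SIAM J.~Appl.~Algebra Geom.} {\bf 5} (2021), 455--478.

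\bibitem{HI} H.~Hirai and Y.~Iwamasa, A combinatorial algorithm for computing the rank of a generic partitioned matrix with $2\times2$ submatrices, {\it Math.~Program.} {\bf 195} (2022), 1--37.

\bibitem{IIM} H.~Ito, S.~Iwata and K.~Murota, Block-triangularizations of partitioned matrices under similarity/equivalence transformations, {\it SIAM J.~Matrix Anal.~Appl.} {\bf 15} (1994), 1226--1255.

\bibitem{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam, Constructive non-commutative rank computation is in deterministic polynomial time, {\it Comput.~Complexity} {\bf 27} (2018), 561--593.

\bibitem{Iwamasa} Y.~Iwamasa, Blow-up size for the noncommutative rank of linear symbolic matrices with low-rank coefficients, arXiv:2611.31963.

\bibitem{IM} S.~Iwata and K.~Murota, A minimax theorem and a Dulmage--Mendelsohn type decomposition for a class of generic partitioned matrices, {\it SIAM J.~Matrix Anal.~Appl.} {\bf 16} (1995), 719--734.

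\bibitem{Kavitha} T.~Kavitha, A size-popularity tradeoff in the stable marriage problem, {\it SIAM J.~Comput.} {\bf 43} (2014), 52--71.

\bibitem{Schmidt} W.~M.~Schmidt, On heights of algebraic subspaces and diophantine approximations, {\it Ann.~of Math.} {\bf 85} (1967), 430--472.

\bibitem{Subramanian} A.~Subramanian, A new approach to stable matching problems, {\it SIAM J.~Comput.} {\bf 23} (1994), 671--700.

\bibitem{Gap} {\it A single-copy gap for tensor support functionals on the boundary}, preprint, arXiv:2612.51019.

\end{thebibliography}

\end{document}
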